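\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{main}{Main Theorem}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defin}{Definition}[section]
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\CC}{{\bf C}}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Gonality, Anisotropic Monodromy and Polynomial Uniformity over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Preliminary}

In this paper we study how small the integral monodromy of a variation of Hodge structure over a curve can be. Our motivation is the polynomial form of the uniformity problem over function fields. It asks whether torsion, isogenies, congruences and endomorphism rings in a family are bounded by a fixed power of the gonality of the base, independently of its genus and of the height of the family. The model is Abramovich's lower bound [Ab] for the gonality of modular curves. In higher dimension one must control all the curves on a Shimura variety at once, including those which run close to special subvarieties.

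We solve this problem when the monodromy is anisotropic over $\Q$, in every rank and weight. This includes all families which come from compact Shimura varieties.

\medskip

By a {\em variation} we mean a finite direct sum of polarizable variations of Hodge structure on local systems of free $\Z$-modules. The same letter $V$ denotes a variation and its fiber. Let $\Gamma\subset GL(V)$ be the monodromy group. The identity component $G$ of its Zariski closure is semisimple [D], [S]. We call $V$ {\em anisotropic} if $G$ contains no non-trivial $\Q$-split torus, or equivalently if $G(\Q)$ has no unipotent element other than $1$. The {\em monodromy ring} $\Z[\Gamma]$ is the additive span of $\Gamma$ in $\End(V)$. The discriminant of a subring of $\End(V)$ with $\Z$-basis $(a_i)$ is $|\det(\tr(a_ia_j))|$. The gonality of a curve means that of its smooth completion.

Our main result is the following.

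\begin{main}\label{main}
For each $r$ there is a number $\kappa=\kappa(r)$ with the following property. Let $U$ be a smooth connected complex algebraic curve of gonality $\gamma$, and let $V$ be an anisotropic variation of rank $r$ on $U$. Then

\medskip
\noindent (i). $\disc\Z[\Gamma]\leq(2\gamma)^\kappa$.

\medskip
\noindent (ii). One positive integer $\nu\leq(2\gamma)^\kappa$ kills the cokernel of $\End_\Gamma(V)\to\End_\Gamma(V/NV)$ for every $N$. The discriminant of $\End_\Gamma(V)$ and the order of $H^1(U,V)_{tors}$ are at most $(2\gamma)^\kappa$.

\medskip
\noindent (iii). Every $\Gamma$-stable lattice in $V_\Q$ contains a $\Gamma$-submodule isomorphic to $V$ of index at most $(2\gamma)^\kappa$.

\medskip
\noindent (iv). If $V'$ is a second such variation and $V/NV\cong V'/NV'$ for some $N>(2\gamma)^\kappa$, then the local systems $V_\Q$ and $V'_\Q$ are isomorphic.
\end{main}

For $V=H_1$ of an abelian scheme the theorem reads as follows.

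\begin{cor}\label{cor;ab}
Let $X$ be an abelian variety of dimension $g$ over $F=\CC(U)$ with anisotropic monodromy, and put $\kappa=\kappa(2g)$. If the $F/\CC$-trace of $X$ is zero, then $\#X(F)_{tors}\leq(2\gamma)^\kappa$. If all monodromy invariant endomorphisms of $H_1$ are algebraic, then $\disc\End_F(X)\leq(2\gamma)^\kappa$, and every abelian variety $F$-isogenous to $X$ receives an $F$-isogeny from $X$ of degree at most $(2\gamma)^\kappa$.
\end{cor}

For the second consequence, fix a simply connected semisimple anisotropic $\Q$-group ${\bf G}\subset SL_n$, with no $\Q$-factor compact over ${\bf R}$, whose symmetric space ${\cal D}$ is Hermitian. Put $\Lambda_0={\bf G}(\Q)\cap SL_n(\Z)$. For a torsion-free $\Lambda\subset\Lambda_0$, call a holomorphic map from a smooth projective curve $C$ to $\Lambda\backslash{\cal D}$ {\em generic} if the image of $\pi_1(C)$ is Zariski dense in ${\bf G}$.

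\begin{cor}\label{cor;sh}
There are $c,\delta>0$, depending only on ${\bf G}\subset SL_n$, such that for every torsion-free congruence subgroup $\Lambda\subset\Lambda_0$, every generic curve on $\Lambda\backslash{\cal D}$ has gonality at least $c\,[\Lambda_0:\Lambda]^\delta$.
\end{cor}

We add a few remarks on the scope of these statements.

\begin{rem}
(i). A power of $\gamma$ is necessary. Take a Shimura curve carrying a family of abelian surfaces with quaternionic multiplication. Its $\Gamma_0(p)$ cover has gonality $O(p)$, and for almost all $p$ the monodromy ring of the cover has discriminant divisible by $p^2$. We do not try to find the best $\kappa$.

\medskip
(ii). The group $G$ is not fixed in the main theorem, so the theorem has content even without level structure. For instance, (i) bounds the discriminant of the center of $\Q[\Gamma]$.

\medskip
(iii). Part (iv) is a Frey-Mazur statement. For abelian schemes it gives an isogeny whenever flat homomorphisms between their $H_1$ are algebraic. This condition can fail for non-rigid families.
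\end{rem}

\begin{rem}
Anisotropy is essential to our proof, through lemmas \ref{lemm;red} and \ref{lemm;short}. We do not solve the problem for isotropic monodromy, and in particular we say nothing about generic curves on ${\cal A}_g$.
\end{rem}

\subsection{The Layout of the Paper}

In section \ref{sec;ring} we attach a height to each subalgebra spanned by a subgroup of $\Gamma$, at each point of the universal cover. Two subalgebras of small height generate a subalgebra of small height.

In section \ref{sec;hardy} we show that the energy of a space of flat sections satisfies a Hardy inequality, with a constant depending only on the rank. We will apply this to the commutant of a subalgebra of small height. That commutant need not be monodromy invariant, but it is single-valued on large balls of the metric defined by its own energy.

Section \ref{sec;loc} is the technical center of the paper and uses no Hodge theory. We prove that on a curve of gonality $\gamma$, a Hardy inequality on balls of radius about $\log 2\gamma$ implies a global one. The logarithm is what makes our bounds polynomial.

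In section \ref{sec;proof} we combine these results.

\subsection{A Short Survey on Uniformity over Function Fields}

For full level structures, the growth of genus and gonality is due to Hwang-To [HT] and Brunebarbe [Bru], among others. For other level structures over a {\em fixed} curve it is studied by Cadoret-Tamagawa [CT] and Ellenberg-Hall-Kowalski [EHK], with constants depending on the family.

Bakker and Tsimerman proved geometric Frey-Mazur theorems for abelian surfaces with quaternionic multiplication in terms of the genus [BT1], and for elliptic curves in terms of the gonality [BT2]; see also [Sa]. They also bounded the torsion of abelian varieties with real multiplication [BT3]. Li [Li] studies curves of low genus on compact Shimura surfaces without level structure.

Looper and Yap [LY] recently bounded the torsion of all traceless abelian varieties in terms of dimension and gonality, by an inexplicit constant. Gao and Gu [GG] gave explicit bounds. These are polynomial in the genus when no factor has good reduction everywhere, and more than exponential in the gonality. Anisotropic families have potentially good reduction everywhere, so corollary \ref{cor;ab} is largely complementary to their polynomial bound.

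Several ideas below are borrowed. Converting gonality into test functions goes back to Li-Yau and Korevaar, and is used in [Ab] and [EHK]. Lemma \ref{lemm;one} sharpens the subharmonicity behind the theorem of the fixed part, and replaces the volume estimates of [HT] and [BT2]. The scales in section \ref{sec;proof} follow the usual pattern of reduction theory. Engel and Tayou [ET] use the same anisotropy condition for a different finiteness problem. Finally, we rely on a theorem of Filtser et al.\ [F] on graphs of bounded treewidth.

\section{The Monodromy Ring and its Subalgebras}\label{sec;ring}

In this section $R=\Z[\Gamma]$, and $c$ denotes positive constants depending only on $r$. The algebra $R_\Q$ is semisimple, so $D=\disc R$ is not zero.

\subsection{The Averaging Operator}

We use Higman's substitute for averaging over a finite group.

\begin{defin}
A positive integer $\nu$ is a denominator for $\Gamma$ if there is an element $\sum b_i\otimes b_i'\in R\otimes R$ such that
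$$\sum gb_i\otimes b_i'=\sum b_i\otimes b_i'g\quad(g\in\Gamma),\qquad \sum b_ib_i'=\sum b_i'b_i=\nu.$$
\end{defin}

For any additive map $u$ between $R$-modules, $T(u)=\sum b_iub_i'$ is then equivariant. If $u$ is equivariant, then $T(u)=\nu u$.

\begin{lemm}\label{lemm;den}
(i). There is a denominator $\nu\leq cD^r$.

\noindent (ii). If $\nu$ is a denominator for a subgroup $\Gamma_1$ of finite index, then $[\Gamma:\Gamma_1]\nu$ is one for $\Gamma$.

\noindent (iii). Let $\nu$ be a denominator, and let $L,L'$ be $R$-modules which are free of finite rank over $\Z$. The pairing $\tr(uv)$ between $\Hom_\Gamma(L,L')$ and $\Hom_\Gamma(L',L)$ has determinant dividing $\nu^q$, where $q$ is their common rank. Moreover $D\leq(r\nu)^{r^2}$.
\end{lemm}

\noindent Proof: (i). Let $(a_i)$ be a basis of $R$ and $(a^i)$ the dual basis, so that $Da^i\in R$. The symmetric tensor $\sum a_i\otimes a^i$ satisfies the first identity. The element $\zeta=\sum a_ia^i$ is central. It equals $n/l$ on a factor $M_n(\CC)$ of $R_\CC$ which acts on $V_\CC$ with multiplicity $l$. So $\zeta$ has one of finitely many minimal polynomials, and $cD^{r-1}\zeta^{-1}\in R$ for some integer $c$. Take $b_i=cD^{r-1}\zeta^{-1}a_i$ and $b_i'=Da^i$.

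(ii). Use $\sum_g\sum_i gb_i\otimes b_i'g^{-1}$, where $g$ runs over representatives of $\Gamma/\Gamma_1$.

(iii). The lattice $\Hom_\Gamma(L',L)$ is saturated in $\Hom(L',L)$. So every integral linear form on it is $v\mapsto\tr(uv)$ for some $u\in\Hom(L,L')$. Since $\tr(T(u)v)=\nu\tr(uv)$, the first claim follows. For $L=L'=R$ it bounds the discriminant of the regular trace form by $\nu^{r^2}$. On each factor of $R_\CC$, the trace on $V$ is $l/n\leq r$ times the regular trace. $\Box$

\subsection{The Consequences of Anisotropy}

\begin{lemm}\label{lemm;red}
It suffices to prove part (i) of the main theorem when $U=C$ is projective and $\Gamma\subset G(\Q)$. In that case every subgroup of $\Gamma$ spans a semisimple $\Q$-algebra.
\end{lemm}

\noindent Proof: Let $\Gamma_1$ be the kernel of reduction modulo $3$. The eigenvalues of $g\in\Gamma_1$ are congruent to $1$ modulo $3$, so they generate a torsion-free group. Hence the Zariski closure of $\langle g\rangle$ is connected, and $g\in G$. On the corresponding cover the local monodromies are quasi-unipotent, hence unipotent, hence trivial. So the variation extends to the completion of the cover [S], which has gonality at most $3^{r^2}\gamma$. By lemma \ref{lemm;den}, a polynomial bound for $\Gamma_1$ gives one for $\Gamma$.

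The Zariski closure of a subgroup of $G(\Q)$ has trivial unipotent radical, because that radical is defined over $\Q$. So the subgroup acts semisimply. $\Box$

\medskip
We keep these assumptions for the rest of the section. A point $x$ of the universal cover $\tilde C$ gives a Hodge metric on $V_\CC$, and a Hilbert-Schmidt norm $|\cdot|_x$ on its tensor spaces. We have $|gag^{-1}|_{gx}=|a|_x$.

\begin{lemm}\label{lemm;short}
There is $\sigma=\sigma(r)>0$ such that $|a|_x\geq\sigma$ for all $x$ and all non-zero $a\in R$.
\end{lemm}

\noindent Proof: The connected semisimple subgroups of $GL_r$ over $\bar\Q$ form finitely many conjugacy classes, each with a representative defined over $\Q$. Fix these representatives, and choose $b\in GL_r(\bar\Q)$ such that $G_0=bGb^{-1}$ is one of them. Fix homogeneous generators $f_1,\dots,f_n$, of positive degree, for the rational polynomials on $M_r$ invariant under conjugation by $G_0$.

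If $k=\deg f_j$, the multilinear polarization of $f_j$ restricts to a conjugation invariant function on $G_0^k$. By Vinberg [V], the map $G_0^k/\!/G_0\to GL_r^k/\!/GL_r$ is finite. By Procesi [P], our function is therefore integral over the $\Q$-algebra generated by the traces of words. Multiplying $f_j$ by an integer, we make it integral over the $\Z$-algebra they generate. By multilinearity, $f_j(bab^{-1})$ is then an algebraic integer for every $a\in R$.

If all these numbers vanish, then $0$ lies in the closure of the $G$-orbit of $a$. By Kempf [K], a one-parameter subgroup of $G$ defined over $\Q$ drives $a$ to $0$. As $G$ is anisotropic, this forces $a=0$. So for $a\neq0$, after replacing $b$ by a Galois conjugate, we have $|f_j(bab^{-1})|\geq1$ for some $j$.

By the theorem of the fixed part, the Weil operator at $x$ normalizes $G$. Also $G$ preserves the polarization. Hence $G(\CC)$ is stable under the Hodge adjoint, and the Hodge metric is invariant under a maximal compact subgroup $K_x\subset G(\CC)$. Fix once and for all a maximal compact $K_0\subset G_0(\CC)$ and a $K_0$-invariant metric. Multiply $b$ on the left by an element of $G_0(\CC)$ so that $bK_xb^{-1}=K_0$. The two metrics then differ by a positive operator commuting with $G$. Multiplying $b$ on the right by an element of the centralizer of $G$, we make it an isometry. Neither change affects $f_j(bab^{-1})$, since $a$ lies in the span of $G$. Thus $1\leq c|a|_x^{\deg f_j}$. $\Box$

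\subsection{The Height of a Subalgebra}

Let ${\cal A}$ be the set of $\Q$-spans of subgroups of $\Gamma$. It is stable under conjugation by $\Gamma$. It also contains the algebra $A\vee A'$ generated by any two of its members. For $A\in{\cal A}$, let $W_A$ be its commutant in $\End(V_\CC)$. Let $\pi_A$ be the projector of $\End(V_\CC)$ onto $A_\CC$ which is orthogonal for the form $\tr(ab)$.

We identify $z\otimes z'$ with the operator $y\mapsto zyz'$. This preserves Hilbert-Schmidt norms. Since $\pi_A$ commutes with left and right multiplication by $A$,
\begin{equation}\label{eq;WW}
\pi_A\in W_A\otimes W_A.
\end{equation}

\begin{defin}
The height of $A\in{\cal A}$ at $x\in\tilde C$ is
$$h_x(A)=\log\disc(A\cap R)+\log|\pi_A|_x.$$
\end{defin}

Both terms are non-negative.

\begin{prop}\label{prop;height}
There is $K=K(r)\geq1$ such that the following holds whenever $t\geq1$ and $h_x(A)\leq t$.

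\noindent (i). If $h_x(A')\leq t$, then $h_x(A\vee A')\leq Kt$.

\noindent (ii). If $g\in\Gamma$ and $|gzg^{-1}|_x\leq e^t|z|_x$ for all $z\in W_A$, then $h_x(A\vee\Q[g])\leq Kt$.

\noindent Moreover, only finitely many $A\in{\cal A}$ have height at most $t$ somewhere on a given compact subset of $\tilde C$.
\end{prop}

\noindent Proof of proposition \ref{prop;height}:

\noindent Step 1: For $g$ as in (ii), the space $gA$ is spanned by elements of $R$ of norm at most $e^{ct}$.

Put $p(y)=g\pi_A(g^{-1}y)$. In terms of (\ref{eq;WW}), the operator $p$ is obtained by conjugating the first factor by $g$. So its norm is at most $e^{2t}$. Its image is $gA_\CC$, and $\tr(p(y)b)=\tr(yb)$ for $b\in A_\CC g^{-1}$. Taking for $y$ the Hodge adjoint of $b$, we see that all singular values of the trace pairing between $gA_\CC$ and $A_\CC g^{-1}$ are at least $e^{-2t}$.

On the lattices $g(A\cap R)$ and $(A\cap R)g^{-1}$ this pairing has determinant $\pm\disc(A\cap R)$. So the product of their covolumes is at most $e^{ct}$. By lemma \ref{lemm;short}, all their successive minima are at least $\sigma$. By Minkowski's second theorem, they are therefore all at most $e^{ct}$.

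The case $g=1$ gives the finiteness assertion.

\medskip
\noindent Step 2: If $A''\in{\cal A}$ is generated as an algebra by elements of $R$ of norm at most $e^{ct}$, then $h_x(A'')\leq c't$.

Indeed, $A''$ has a basis of monomials of length at most $r^2$ in the generators. Their Gram determinant for the trace form is a non-zero multiple of $\disc(A''\cap R)$, of size at most $e^{c't}$. Cramer's rule bounds the dual basis, and hence $\pi_{A''}$, in the same way.

Now (i) and (ii) follow, since $A\vee\Q[g]$ is generated by $A$ and $gA$. $\Box$

\section{The Flat Sections and the Hardy Inequality}\label{sec;hardy}

In this section $E$ is a polarized complex variation of Hodge structure on a connected Riemann surface $\Omega$, not necessarily compact. We write $|d\varphi|^2$ for the conformally invariant $2$-form $d\varphi\wedge*d\varphi$. A continuous non-negative $2$-form $e=e(z)\,dx\,dy$ defines the length element $\sqrt{e(z)}\,|dz|$, and so a pseudo-distance. In a local coordinate we identify such forms with their densities.

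The flat connection is $\nabla+\Theta\,dz+\Theta^*d\bar z$. Here $\nabla$ is unitary for the Hodge metric and preserves the Hodge decomposition, while $\Theta$ is holomorphic and lowers the Hodge degree by one. For a non-zero flat section $w$ put
$$q(w)=\frac{|\Theta w|^2+|\Theta^*w|^2}{|w|^2}\,dx\,dy.$$

\begin{lemm}\label{lemm;one}
We have $|d\log|w||^2\leq2q(w)$. Moreover $\int\varphi^2q(w)\leq B\int|d\varphi|^2$ for all compactly supported Lipschitz functions $\varphi$, where $B$ depends only on the rank of $E$.
\end{lemm}

\noindent Proof: Put $u=|w|^2$ and $S=|\Theta w|^2+|\Theta^*w|^2$. Flatness means $\nabla_zw=-\Theta w$ and $\nabla_{\bar z}w=-\Theta^*w$. Therefore
$$u_z=-2\langle\Theta w,w\rangle,\qquad u_{z\bar z}=2S.$$
Let $w_p$ be the Hodge components of $w$. Put $x_p=|w_p|$ and $\alpha_p=|\langle\Theta w_p,w_{p-1}\rangle|$. Summing over the $p$ with $\alpha_p\neq0$, we get
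$$S\geq\sum\alpha_p^2(x_p^{-2}+x_{p-1}^{-2})\geq2\sum\frac{\alpha_p^2}{x_px_{p-1}}.$$
At most $n={\rm rank}\,E$ of the $x_p$ are non-zero. So $\sum x_px_{p-1}\leq(1-\delta)u$, with $\delta=1-\cos\frac{\pi}{n+1}$. By Cauchy-Schwarz,
$$|u_z|^2\leq4\Bigl(\sum\alpha_p\Bigr)^2\leq2S\sum x_px_{p-1}\leq2(1-\delta)Su.$$
Hence $|(\log u)_z|^2\leq2q(w)$, which is the first claim, and $(\log u)_{z\bar z}\geq2\delta q(w)$. Integration by parts gives
$$2\delta\int\varphi^2q(w)\leq2\Bigl(\int|\varphi_z|^2\Bigr)^{1/2}\Bigl(2\int\varphi^2q(w)\Bigr)^{1/2}.$$
The second claim follows. $\Box$

\medskip
For a local subsystem $W\subset E$, define its {\em energy} using Hilbert-Schmidt norms:
$$e_W=\bigl(\|\Theta|_W\|^2+\|\Theta^*|_W\|^2\bigr)\,dx\,dy.$$
It increases with $W$. If $w$ is a non-zero local flat section of $W$ or of $W\otimes W$, then $q(w)\leq4e_W$. Thus
\begin{equation}\label{eq;lip}
|d\log|w||^2\leq9e_W.
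\end{equation}

\begin{prop}\label{prop;hardy}
If $W$ has trivial monodromy on $\Omega$, then $\int\varphi^2e_W\leq B\int|d\varphi|^2$ for all compactly supported Lipschitz functions $\varphi$. The constant $B$ depends only on the rank of $E$.
\end{prop}

\noindent Proof: Let $z_1,\dots,z_n$ be a flat basis of $W$. Let $w_j$ be the tuple of all its $j$-fold wedge products, viewed as a flat section of a direct sum of copies of $\wedge^jE$. By lemma \ref{lemm;one} it suffices to show that $e_W\leq c\sum_jq(w_j)$ at each point.

A constant unitary change of the basis does not alter $q(w_j)$. So at the given point we may assume that the $z_i$ are orthogonal, with non-increasing norms. Then $q(z_1\wedge\dots\wedge z_j)\leq2^nq(w_j)$. Complete the $z_i/|z_i|$ to an orthonormal basis of $E$. In this basis
$$q(z_1\wedge\dots\wedge z_j)=2\Bigl|\sum_{i\leq j}\Theta_{ii}\Bigr|^2+\sum_{i\leq j<l}\bigl(|\Theta_{li}|^2+|\Theta_{il}|^2\bigr).$$
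For $1\leq j\leq n$ these expressions control every entry in the first $n$ rows and columns of $\Theta$. $\Box$

\section{The Localization on a Curve of Given Gonality}\label{sec;loc}

In this section $C$ is a compact connected Riemann surface, $f:C\to{\bf P}^1$ has degree $\gamma$, and $c,c_1,c_2$ are absolute constants. Our goal is the following theorem.

\begin{theo}\label{theo;loc}
For each $B\geq1$ there is $K_B\geq2$ with the following property. Put $\rho=K_B\log2\gamma$. Let $e$ be a continuous non-negative $2$-form on an open set $\Omega\subset C$. Suppose that
$$\int\varphi^2e\leq B\int|d\varphi|^2$$
for all Lipschitz $\varphi$ compactly supported in an open $e$-ball of radius $\rho$ in $\Omega$. Then
$$\int\varphi^2e\leq4\rho^2\int|d\varphi|^2$$
for all Lipschitz $\varphi$ compactly supported in $\Omega$.
\end{theo}

No curvature bound on $e$ is assumed, and balls may have arbitrarily small mass. So a piece of $C$ of small mass need not have small diameter. We first show how to cut $C$ into pieces of small diameter.

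\subsection{The Random Decomposition of a Conformal Metric}

A {\em tree decomposition} of a finite graph is a family of vertex sets, called bags, indexed by a tree. Every vertex and every edge must lie in some bag, and the bags containing a given vertex must form a subtree. We use the main theorem of [F].

\begin{theo}\label{theo;pad}
Let a finite connected graph with non-negative edge lengths have a tree decomposition with bags of size at most $n$, where $n\geq2$. For each $\Delta>0$ there is a random partition of its vertices into clusters of diameter at most $\Delta$, for the graph distance, with the following property. For $0\leq\tau\leq1/c$, any given ball of radius $\tau\Delta$ lies in a single cluster with probability at least $e^{-c\tau\log n}$.
\end{theo}

\begin{prop}\label{prop;dec}
Let $\omega$ be a continuous positive $2$-form on $C$, with total mass $M$ and distance $d$. For each $s\geq1$ there is a random finite family of functions $\psi_i:C\to[0,1]$ such that

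\noindent (i). the $\psi_i$ are $(2/s)$-Lipschitz, and the sets $\{\psi_i>0\}$ are disjoint and of diameter at most $cs\log(2\gamma+M)$;

\noindent (ii). for each $x\in C$, with probability at least $1/2$ some $\psi_i(x)$ equals $1$.
\end{prop}

\noindent Proof of proposition \ref{prop;dec}: We approximate $(C,d)$, up to an absolute additive error, by a graph with small bags.

\medskip
\noindent Step 1: A tree of rectangles.

Choose a square $Q_0\subset\CC$ with all finite branch values in its interior. Take it so large that $f^{-1}(\partial Q_0)$ has length at most $1$, and every point over the exterior is within distance $1$ of $f^{-1}(\partial Q_0)$. Let $w$ be the Lebesgue density of $f_*\omega$. It has a positive lower bound on $Q_0$. Put $m(Q)=M^{-1}\int_Qw$, so $m(Q_0)<1$.

If a segment $I$ avoids the branch values, then $f^{-1}(I)$ consists of $\gamma$ arcs. By Cauchy-Schwarz their total length $\ell(I)$ satisfies $\ell(I)^2\leq\gamma|I|\int_Iw$.

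Let $Q\subset Q_0$ be a rectangle. Parametrize a longer side affinely by $t\in[0,1]$. Let $I_t$ be the perpendicular segment across $Q$, and let $F(t)$ be the $m$-mass of the part before $I_t$. Then $\ell(I_t)^2\leq\gamma MF'(t)$ for almost all $t$, and
$$\int_0^1\frac{F'(t)\,dt}{\sqrt{F(t)(m(Q)-F(t))}}=\pi.$$
So we can choose $t\in[\frac13,\frac23]$ such that the {\em cut} $I=I_t$ avoids the branch values and
$$\ell(I)^2\leq10\gamma M\lambda(I)^{1/2},\qquad\lambda(I)=\min\{F(t),m(Q)-F(t)\}.$$
Choose a set ${\cal N}(I)\subset f^{-1}(I)$ of at most $n=\gamma+\sqrt{10\gamma M}$ points, such that every point of $f^{-1}(I)$ is within $\lambda(I)^{1/4}$ of it. We also regard the four sides of $Q_0$ as cuts, with $\lambda=1$.

Cutting repeatedly, we get an infinite binary tree ${\cal T}$ of closed rectangles with root $Q_0$. Their aspect ratios are at most $3$. Five cuts {\em belong} to $Q\in{\cal T}$: its own, and the four from which its sides are inherited. The rectangles to which a given cut belongs form a connected subtree. The {\em frame} of $Q$ is the union of $\partial Q$ and its own cut.

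\medskip
\noindent Step 2: Balancing the tree, in the manner of a centroid decomposition.

For $i\geq0$ put $v_i(Q)=\lfloor2^im(Q)\rfloor$. Let $S_i$ consist of $Q_0$ and of all $Q$ whose two children both have $v_i$ smaller than $v_i(Q)$. These sets are finite and increasing, and $S_0=\{Q_0\}$. Let $\Sigma_i$ be the union of the frames of the members of $S_i$. From the definition,
\begin{equation}\label{eq;light}
\lambda(I)\geq2^{-i}\quad\Longrightarrow\quad I\subset\Sigma_i.
\end{equation}

Let $P$ be a component of ${\cal T}\setminus S_i$, with top rectangle $Q$. If $v_i(Q)=0$, then $P$ contains all descendants of $Q$, and we put $Q'=\emptyset$. Otherwise the descendants of $Q$ with the same value of $v_i$ form a chain ending at some $Q'\in S_i$, and the branches leaving the chain above $Q'$ have $v_i=0$. So $P$ has at most two neighbors, the parent of $Q$ and $Q'$.

The open sets $O_P={\rm int}(Q)\setminus Q'$ partition $Q_0\setminus\Sigma_i$, and $m(O_P)<2^{-i}$. The boundary of $O_P$ lies on the frames of the neighbors of $P$. The frames of the members of $P$ lie in $O_P\cup\Sigma_i$.

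Next, $P$ contains at most two members of $S_{i+1}$. Along the chain $v_{i+1}$ takes at most two values, so at most one member lies on it. A member off the chain has $v_{i+1}=1$, so none of its proper descendants is in $S_{i+1}$. Two such members would thus have disjoint interiors and total mass at least $2^{-i}$, which is impossible.

Finally, $O_P$ contains at least a third of the area of $Q$. Since $w$ is bounded below, the diameters of the $O_P$ tend to $0$ uniformly as $i\to\infty$. Fix $N$ such that every point of $C$ is within distance $1$ of $f^{-1}(\Sigma_N)$.

\medskip
\noindent Step 3: The graph.

Form a tree of indices. It has a top index, and below it the pairs $(i,P)$, where $0\leq i<N$ and $P$ is a component of ${\cal T}\setminus S_i$. The parent of $(i+1,P')$ is the pair $(i,P)$ with $P'\subset P$. Label the top index by $\{Q_0\}$. Label $(i,P)$ by the neighbors of $P$ together with $P\cap S_{i+1}$. Each label has at most four members.

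Let ${\cal G}$ have as vertex set the disjoint union of the ${\cal N}(I)$, over the cuts belonging to members of $S_N$. The bag of an index is the union of the ${\cal N}(I)$ over the cuts belonging to members of its label. Join any two vertices in a common bag by an edge whose length is their distance in $C$. The graph is connected, $d_{\cal G}\geq d$, and the bags have at most $20n$ elements.

To see that this is a tree decomposition, let ${\cal Y}\subset{\cal T}$ be the subtree of rectangles to which a given cut belongs. Suppose that the label of $(i,P)$ meets ${\cal Y}$. If a neighbor of $P$ lies in ${\cal Y}$, then the label of the parent index also meets ${\cal Y}$. Otherwise ${\cal Y}\subset P$, so ${\cal Y}$ misses $S_i$ and meets $S_{i+1}$. This determines $(i,P)$, and it excludes $Q_0\in{\cal Y}$. So among the indices whose labels meet ${\cal Y}$, all but one have their parent in the same set. Hence they form a subtree.

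\medskip
\noindent Step 4: Comparison of distances.

Finitely many points of the plane lie on two of the cuts used in ${\cal G}$. Call the points of $C$ above them exceptional. A non-exceptional $x\in f^{-1}(\Sigma_N)$ lies over a unique such cut $I$. Let $\hat x\in{\cal N}(I)$ be a nearest point. We claim that
\begin{equation}\label{eq;dist}
d_{\cal G}(\hat x,\hat y)\leq d(x,y)+c.
\end{equation}

Take a path from $x$ to $y$, of length at most $d(x,y)+1$, which avoids the exceptional points. Let $j$ be the least index such that it meets $f^{-1}(\Sigma_j)$. For $j\leq i\leq N$, let $x_i$ and $y_i$ be its first and last points over $\Sigma_i$.

Suppose that $x_{i+1}\neq x_i$. Then $f(x_{i+1})$ lies in some $O_P$ of level $i$, on the frame of a member of $P\cap S_{i+1}$. The point $f(x_i)$ lies on $\partial O_P$. So $\hat x_{i+1}$ and $\hat x_i$ both lie in the bag of $(i,P)$. Moreover $d(x_{i+1},\hat x_{i+1})\leq2^{-i/4}$ by (\ref{eq;light}). The same holds for the $y_i$.

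The vertices $\hat x_j$ and $\hat y_j$ also share a bag. For $j=0$ it is the top bag, and for $j>0$ the whole path lies over one $O_P$ of level $j-1$. Therefore
$$d_{\cal G}(\hat x,\hat y)\leq d(x,y)+1+4\Bigl(1+\sum_{i\geq0}2^{-i/4}\Bigr),$$
which proves (\ref{eq;dist}).

\medskip
\noindent Step 5: The functions.

Let ${\cal V}$ be the set of all the vertices $\hat x$. Every point of $C$ is within distance $3$ of ${\cal V}$, and $d_{\cal G}\leq d+c_2$ on ${\cal V}$. Apply theorem \ref{theo;pad} with $\Delta=cs\log(2\gamma+M)$, where $c$ is so large that each ball of radius $s+6+c_2$ lies in one cluster with probability at least $1/2$. Let $Y_i$ be the non-empty intersections of the clusters with ${\cal V}$, and put
$$\psi_i(x)=\min\Bigl\{1,\ \frac1s\bigl(d(x,{\cal V}\setminus Y_i)-d(x,Y_i)\bigr)_+\Bigr\}.$$
If $\psi_i(x)>0$, then all points of ${\cal V}$ nearest to $x$ lie in $Y_i$. This gives (i). If the ball of radius $s+6+c_2$ in ${\cal G}$ about one such nearest point lies in a cluster, then the corresponding $\psi_i(x)$ equals $1$. This gives (ii). $\Box$

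\subsection{From Balls to the Whole Curve}

We need a theorem of Grigor'yan, Netrusov and Yau [GNY], which refines an argument of Korevaar.

\begin{theo}\label{theo;gny}
Let $\mu$ be a finite non-zero measure without atoms on the round sphere, and let $n\geq1$. There are $n$ annuli $Z_j=\{a_j\leq{\rm dist}(\cdot,z_j)<b_j\}$, with $a_j\geq0$, each of measure at least $\mu(S^2)/(cn)$, whose doubles $2Z_j=\{a_j/2\leq{\rm dist}(\cdot,z_j)<2b_j\}$ are disjoint.
\end{theo}

\noindent Proof of theorem \ref{theo;loc}: Put $\epsilon=1/(4\rho^2)$. Suppose that $\int|d\varphi|^2<\epsilon\int\varphi^2e$ for some compactly supported $\varphi$, which we may take to be smooth. For a smooth compactly supported $\xi:\Omega\to[0,1]$ write
$$a(\xi)=e(\{\xi=1\}),\qquad b(\xi)=e(\supp\xi)+\epsilon^{-1}\int|d\xi|^2.$$

\noindent Step 1: We use Maz'ya's truncation to find $\xi$ with $b(\xi)<72a(\xi)$.

Let $m_j=e(\{|\varphi|\geq2^j\})$ and $S=\sum_{j\in\Z}4^jm_j$. Let $D_j$ be the integral of $|d\varphi|^2$ over $\{2^{j-1}<|\varphi|<2^j\}$. Since $\int\varphi^2e\leq4S$,
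$$\sum_j4^j\bigl(m_{j-1}+4^{-j}\epsilon^{-1}D_j\bigr)<8S.$$
So $m_{j-1}+4^{-j}\epsilon^{-1}D_j<8m_j$ for some $j$. Take $\xi=\chi(2^{-j}|\varphi|)$, where $\chi$ is smooth and monotone, $\chi=0$ on $[0,\frac12]$, $\chi=1$ on $[1,\infty)$ and $|\chi'|\leq3$.

\medskip
\noindent Step 2: We arrange that
\begin{equation}\label{eq;ab}
0<b(\xi)\leq c_1\min\{a(\xi),\gamma/\epsilon\}.
\end{equation}

This already holds if $a=a(\xi)\leq\gamma/\epsilon$. Otherwise put $n=\lceil a\epsilon/\gamma\rceil$, so that $\gamma/(2\epsilon)\leq a/n\leq\gamma/\epsilon$. Apply theorem \ref{theo;gny} to the push-forward of $e|_{\{\xi=1\}}$. For one of the annuli $Z$, the set $f^{-1}(2Z)$ contributes at most $72a/n$ to $b(\xi)$.

Choose a smooth $\chi:S^2\to[0,1]$, equal to $1$ on $Z$ and supported in $2Z$, with $\int|d\chi|^2\leq c$. Then $\int|d(\chi\circ f)|^2\leq c\gamma$. The function $\xi'=\xi\cdot(\chi\circ f)$ has $a(\xi')\geq a/(cn)$ and $b(\xi')\leq144a/n+2c\gamma/\epsilon$. So it satisfies (\ref{eq;ab}).

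\medskip
\noindent Step 3: Let $\xi$ satisfy (\ref{eq;ab}), and put $a=a(\xi)$. Choose a continuous positive form $\omega$ on $C$ such that $\omega\geq e$ on $\supp\xi$, $\omega\geq\epsilon^{-1}|d\xi|^2$ everywhere, and the total mass satisfies $M\leq2c_1\min\{a,\gamma/\epsilon\}$.

The function $\xi$ is $1/(2\rho)$-Lipschitz for $\omega$. So an $\omega$-ball of radius $\rho$ centered in $\{\xi=1\}$ lies in $\supp\xi$. It is therefore contained in the $e$-ball of $\Omega$ with the same center and radius.

Apply proposition \ref{prop;dec} with $s^2=17Bc_1$. As $M\leq8c_1\gamma\rho^2$, we can choose $K_B$, depending only on $B$, so that the supports of the $\psi_i$ have diameter less than $\rho$. By Fubini, in some outcome the points of $\{\xi=1\}$ at which some $\psi_i$ equals $1$ have $e$-mass at least $a/2$. Keep only the $\psi_i$ whose supports meet $\{\xi=1\}$. The hypothesis applies to each of them, and gives
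$$\frac a2\leq\sum_i\int\psi_i^2e\leq B\sum_i\int|d\psi_i|^2\leq\frac{4BM}{s^2}\leq\frac{8a}{17}.$$
This is a contradiction. $\Box$

\section{The Proof of the Main Theorem and its Corollaries}\label{sec;proof}

\subsection{The Bound on the Discriminant}

We prove part (i) of the main theorem. By lemma \ref{lemm;red} we may assume that $U=C$ is projective and $\Gamma\subset G(\Q)$. Let $m=\dim R_\Q\leq r^2$. Take $K$ from proposition \ref{prop;height}, take $B\geq1$ from proposition \ref{prop;hardy} for $E=\End(V_\CC)$, and take $\rho$ from theorem \ref{theo;loc}. For $1\leq k\leq m$ put
$$t_k=7r^3(3K)^{k-1}\rho,\qquad H_k(x)=\min\{h_x(A):A\in{\cal A},\ \dim A=k\}.$$
The function $H_k$ descends to $C$. By the finiteness in proposition \ref{prop;height} it is Lipschitz, unless there is no such $A$, in which case $H_k=+\infty$. Note that $H_1=\log r\leq t_1$.

\medskip
\noindent Step 1: The local algebras. Define
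$$\Omega_k=\{x\in C:\ H_k(x)<3t_k,\ \ H_j(x)>t_j\hbox{ for all }j>k\}.$$
Let $x\in\tilde C$ lie over $\Omega_k$, and let $A$ realize $H_k(x)$. No member of ${\cal A}$ of dimension greater than $k$ has height at most $3Kt_k$ at $x$. By proposition \ref{prop;height}(i), $A$ therefore contains every $A'\in{\cal A}$ with $h_x(A')\leq3t_k$.

In particular $A=A_k(x)$ is unique and locally constant. Its commutant defines a local subsystem $W_k\subset\End(V_\CC)$ on $\Omega_k$. Let $e_k$ be its energy, which is bounded by a continuous form on $C$. For $k<j$ we have $A_k\subset A_j$ over $\Omega_k\cap\Omega_j$. Together with (\ref{eq;WW}) and (\ref{eq;lip}), this gives
\begin{equation}\label{eq;mono}
e_j\leq e_k\ \hbox{ on }\Omega_k\cap\Omega_j\quad(k\leq j),\qquad|dH_k|^2\leq9e_k\ \hbox{ on }\Omega_k.
\end{equation}

\noindent Step 2: A loop in $\Omega_k$ of $e_k$-length at most $t_1$ has monodromy in $A_k$.

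Lift the loop to a path from $x$ to $g^{-1}x$. Along it the algebra $A=A_k$ is constant. For $z\in W_A$, inequality (\ref{eq;lip}) gives
$$|gzg^{-1}|_x=|z|_{g^{-1}x}\leq e^{3t_1}|z|_x.$$
By proposition \ref{prop;height}(ii), $h_x(A\vee\Q[g])\leq3Kt_k$. Hence $g\in A$.

The fundamental group of an open ball of radius $\rho$ is generated by loops of length at most $2\rho+1\leq t_1$. So $W_k$ has trivial monodromy on every such ball. By proposition \ref{prop;hardy} and theorem \ref{theo;loc},
\begin{equation}\label{eq;glob}
\int\varphi^2e_k\leq4\rho^2\int|d\varphi|^2
\end{equation}
for all Lipschitz $\varphi$ compactly supported in $\Omega_k$. Applying this to $(\varphi-\eta)_+$ and letting $\eta\to0$, we extend it to all Lipschitz $\varphi\geq0$ on $C$ which vanish outside $\Omega_k$.

\medskip
\noindent Step 3: The test functions. Let $\beta(u)=\min\{1,\max\{0,u\}\}$, and put
$$\chi_k=\prod_{j>k}\beta(H_j/t_j-1),\qquad\varphi_k=\chi_k\,\beta(3-H_k/t_k),\qquad\mu=\sum_k\varphi_k^2e_k.$$
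Then $\{\varphi_k>0\}=\Omega_k$. We claim that
\begin{equation}\label{eq;dom}
\chi_j^2e_j\leq\mu\quad\hbox{on }\Omega_j.
\end{equation}
At a point of $\Omega_j$, let $k\leq j$ be the largest index with $H_k\leq2t_k$. It exists because $H_1\leq t_1$. Then $\varphi_k=\chi_k=\chi_j>0$ at this point, and (\ref{eq;dom}) follows from (\ref{eq;mono}).

Now differentiate the product defining $\varphi_k$. The term containing $dH_j$ vanishes almost everywhere outside $\Omega_j$. On $\Omega_j$ its square is at most $\chi_j^2|dH_j|^2/t_j^2\leq9\mu/t_1^2$. So $|d\varphi_k|^2\leq9m^2\mu/t_1^2$ almost everywhere. Summing (\ref{eq;glob}) over $k$, we obtain
$$\int_C\mu\leq\frac{36m^3\rho^2}{t_1^2}\int_C\mu\leq\frac{36}{49}\int_C\mu.$$
The integral is finite, so $\mu=0$. Consequently every $\varphi_k$ is constant.

\medskip
\noindent Step 4: Pick a point $x$, and let $k$ be the largest index with $H_k(x)\leq2t_k$. Then $\varphi_k(x)=1$. So $\varphi_k\equiv1$, $\Omega_k=C$ and $e_k=0$. Every loop now has $e_k$-length zero, and step 2 gives $\Gamma\subset A_k$. Thus $A_k=R_\Q$ and
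$$\log\disc R\leq h_x(R_\Q)\leq2t_m\leq14r^3(3K)^{r^2}K_B\log2\gamma.$$
This proves part (i). $\Box$

\subsection{The Torsion, the Isogenies and the Congruences}

We prove the remaining parts, enlarging $\kappa$ as needed. Direct sums of anisotropic variations are anisotropic. By part (i) and lemma \ref{lemm;den}, the monodromy of $V\oplus V'\oplus\Z$ has a denominator $\nu$ bounded by a power of $2\gamma$. Outside part (iv) we take $V'=0$.

Let $L,L'$ be two of these summands, and let $\psi:L/NL\to L'/NL'$ be equivariant. If $u$ is any additive lift of $\psi$, then $T(u)$ is an equivariant lift of $\nu\psi$.

\medskip
\noindent Proof of (ii): The first assertion is the case $L=L'=V$. The case $L=\Z$, $L'=V$ shows that $\nu$ kills
$$H^1(U,V)_{tors}=(V_\Q/V)^\Gamma/{\rm Im}(V_\Q^\Gamma).$$
So this group has order at most $\nu^r$. The bound for $\disc\End_\Gamma(V)$ is lemma \ref{lemm;den}(iii).

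\medskip
\noindent Proof of (iii): Let $L$ be a stable lattice and $L_1$ a saturated submodule. Apply $T$ to an additive projector $L\to L_1$. The kernel $L_2$ of the resulting map satisfies $\nu L\subset L_1\oplus L_2$. By iteration, $\nu^rL$ lies in a direct sum of rationally simple submodules of $L$. So it suffices to treat two stable lattices $L,L'$ in one simple rational module.

Let $E$ be the endomorphism algebra of this module, a division algebra of dimension $q$. Give $E_{\bf R}$ the Haar measure defined by the trace form. By lemma \ref{lemm;den}(iii), the covolumes of $\Hom_\Gamma(L,L')$ and $\Hom_\Gamma(L',L)$ have product at most $\nu^q$. For given $r$ there are finitely many possibilities for $E_{\bf R}$ with its trace form. So Minkowski's theorem gives non-zero elements $u,v$ of these two lattices with $|N_{E/\Q}(vu)|\leq c(r)\nu^q$. Then
$$[L':uL]\leq[L:vuL]=|N_{E/\Q}(vu)|^{({\rm rank}\,L)/q}.$$

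\noindent Proof of (iv): If $\psi$ is an isomorphism modulo $N$, an equivariant lift of $\nu\psi$ has determinant congruent to $\nu^r$ times a unit. For $N>\nu^r$ this determinant is not zero. $\Box$

\medskip
\noindent Proof of corollary \ref{cor;ab}: Shrink $U$ so that $X$ extends to an abelian scheme, and take $V=H_1$. Then $X(F)_{tors}=(V_\Q/V)^\Gamma$, and $V^\Gamma=0$ if the trace is zero [D]. An $F$-isogenous variety is given by a stable lattice in $V_\Q$. If $\End_F(X)=\End_\Gamma(V)$, the embedding in part (iii) is induced by an isogeny. $\Box$

\subsection{The Congruence Covers of a Compact Shimura Variety}

\noindent Proof of corollary \ref{cor;sh}: Constants now depend on ${\bf G}\subset SL_n$. We call a quantity {\em small} if it is bounded by a fixed power of $2\gamma$, where $\gamma$ is the gonality of the generic curve $C$. Let $\Gamma\subset\Lambda$ be the image of $\pi_1(C)$, and let $\bar\Gamma$ be its closure in $\prod_p{\bf G}(\Z_p)$.

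The lattice $\g={\rm Lie}({\bf G})\cap M_n(\Z)$ underlies an anisotropic variation of weight zero on $C$. For $\Gamma'\subset\Lambda_0$, let $R_k(\Gamma')$ be the ring it spans on $\bigoplus_{0\leq i\leq k}\g^{\otimes i}$. By genericity and the main theorem, $[R_k(\Lambda_0):R_k(\Gamma)]$ is finite and small for each fixed $k$.

\medskip
\noindent Step 1: The good primes. We use Nori's theorem [N] in the form given in [Br]: for large $p$, every proper subgroup of ${\bf G}({\bf F}_p)$ lies in a proper algebraic subgroup of bounded complexity. Hence there is a fixed $k$ such that some polynomial of degree at most $k$ in the entries of $\Ad$ vanishes on the subgroup but not on ${\bf G}$. By the Lang-Weil estimate it does not vanish on all of ${\bf G}({\bf F}_p)$ for large $p$. By strong approximation, ${\bf G}({\bf F}_p)$ is the image of $\Lambda_0$.

Put $N=N_0[R_k(\Lambda_0):R_k(\Gamma)]$, where the fixed integer $N_0$ absorbs the primes that are not large. A polynomial as above is a linear form on $R_k(\Lambda_0)\otimes\bar{\bf F}_p$. So $\Gamma$ surjects onto ${\bf G}({\bf F}_p)$ for $p\nmid N$.

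For large $p$, a closed subgroup of ${\bf G}(\Z_p)$ which surjects onto ${\bf G}({\bf F}_p)$ is the whole group [Va]. Also, the finite simple quotients of ${\bf G}(\Z_p)$ are of Lie type in characteristic $p$, and are not subquotients of $SL_n({\bf F}_\ell)$ for any $\ell\neq p$ [LP]. By Goursat's lemma, $\bar\Gamma\supset\prod_{p\nmid N}{\bf G}(\Z_p)$.

\medskip
\noindent Step 2: The primes dividing $N$. Let $\Gamma'$ be the kernel of reduction modulo $N^2$ on $\Gamma$. The corresponding cover of $C$ has small gonality, so the main theorem applies again. Thus $N'=[R_1(\Lambda_0):R_1(\Gamma')]$ is small, and the action of $\Gamma'$ on $\Z\oplus\g$ has a small denominator $\nu$. As $\Hom_{\Gamma'}(\g,\Z)=0$, the integer $\nu$ kills the coinvariants of $\Gamma'$ on $\g$.

For $p\mid N$, let $H_p$ be the closure of $\Gamma'$ in ${\bf G}(\Z_p)$. It is a pro-$p$ group, so $\bar\Gamma\supset\prod_{p\mid N}H_p$. Put $\g_p=\g\otimes\Z_p$, and let ${\mathfrak l}\subset p^2\g_p$ be the $\Z_p$-span of $\log H_p$.

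For $h=\exp X\in H_p$ we have $(\Ad h-1)\g_p\subset[X,\g_p]$. So $\nu\g_p\subset[{\mathfrak l},\g_p]$. Fix an integer $c>0$ such that $c\cdot\ad\g\subset\Z[\Ad\Lambda_0]$. Since ${\mathfrak l}$ is stable under $\Gamma'$, we get $cN'[\g_p,{\mathfrak l}]\subset{\mathfrak l}$. Therefore
$$M\g_p\subset{\mathfrak l},\qquad\hbox{where }M=cN'\nu N^2\hbox{ is small.}$$

Let $v$ be the $p$-adic valuation of $M$. Suppose that $g\in{\bf G}(\Z_p)$ and $g\equiv1\pmod{p^{j+v}}$, with $j\geq v$. Write $\log g=\sum s_i\log h_i$, with $h_i\in H_p$ and $s_i\in p^j\Z_p$. Then
$$\prod h_i^{s_i}\equiv1+\log g\equiv g\pmod{p^{j+v+1}}.$$
By successive approximation, $H_p$ contains the principal congruence subgroup of level $p^{2v}$.

So $\bar\Gamma$ contains the principal congruence subgroup of level $M^2$. Since $\Lambda$ is a congruence subgroup, it contains $\Lambda_0\cap\bar\Gamma$. Hence $[\Lambda_0:\Lambda]\leq M^{2n^2}$ is small. $\Box$

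\end{document}
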